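\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title[Absence of vacuum for large entropy solutions]{Lower bound on density and absence of vacuum for large entropy solutions of 1-D isentropic Euler equations with $\gamma$ near one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Classical solutions of the one-dimensional isentropic Euler equations do not reach vacuum in finite time. Whether this remains true after shocks form is a basic open question of the large data theory. In this paper, we show that there is an absolute constant $\gamma_0>1$ with the following property. If $1<\gamma<\gamma_0$, and the initial data are bounded, Lipschitz and away from vacuum, then in every bounded entropy solution each interval of length $\ell\le1$ carries mass at least of order $(\ell/(1+t))^N$ at time $t$, where $N$ depends only on $\gamma$. Furthermore, the density is positive almost everywhere. There is no restriction on the size of the data, and no regularity of the solution is assumed. As a consequence, for such $\gamma$, the p-system has global large solutions whose specific volume is a locally integrable function.
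\end{abstract}
\maketitle

2020\textit{\ Mathematics Subject Classification:} 76N15, 35L65, 35L67.

\section{{\bf Introduction}}
In Eulerian coordinates, the one-dimensional motion of an isentropic gas is governed by
\beq\label{euler}
\rho_t+(\rho u)_y=0,\qquad (\rho u)_t+(\rho u^2+p)_y=0,\qquad p=\rho^\gamma/\gamma .
\eeq
Here $\rho\ge0$, $u$ and $p$ are the density, velocity and pressure, and $\gamma>1$ is the adiabatic constant. The coefficient in the pressure law is a normalization. In terms of the mass coordinate $x$ and the specific volume $\tau=1/\rho$, the equations become the p-system
\beq\label{psys}
\tau_t-u_x=0,\qquad u_t+p_x=0 .
\eeq
We study the Cauchy problem with data of arbitrary size. Strict hyperbolicity fails at $\rho=0$, and wave interaction estimates degenerate there \cite{LS,CJ,BCZ}. It is therefore important to know whether a solution which starts away from vacuum can produce vacuum later.

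For solutions without shocks the answer is known. Lin \cite{Lin} obtained a lower bound on density of order $(1+t)^{-1}$ for rarefactive solutions. Chen, Pan and Zhu \cite{CPZ,CPZ2} treated compressive solutions when $1<\gamma<3$. Chen \cite{Chen1} proved the optimal bound of order $(1+t)^{-1}$ for all classical solutions and all $\gamma>1$, and later obtained the same order for nonisentropic flow \cite{Chen2}. The proof in \cite{Chen1} is a maximum principle for the $x$-derivatives of the Riemann invariants. That paper names the corresponding problem for solutions with shocks as a major obstacle in the large data theory. The maximum principle does not survive shocks: when two shocks of one family merge, they emit a centered rarefaction, in which one of these derivatives is unbounded above.

For solutions with shocks, lower bounds on density come with the existence theorems of Glimm \cite{Glimm} and Glimm and Lax \cite{GL} for small data, and of Nishida \cite{Nishida} for $\gamma=1$. The theorem of Nishida and Smoller \cite{NS} allows $\gamma>1$, provided $\gamma-1$ times the total variation of the data is small. For each fixed $\gamma>1$, this restricts the size of the data. For arbitrary bounded data, global entropy solutions were constructed by compensated compactness \cite{DiPerna,DCL,LPT,LPS}, but this method only gives $\rho\ge0$. Accordingly, the specific volume in \eqref{psys} has to be treated as a Radon measure \cite{Wagner}. For $\gamma=3$, Golding \cite{Golding} proved trace and partial regularity results for these solutions, which do not exclude vacuum. For the Navier--Stokes equations, Hoff and Smoller \cite{HS} showed that vacuum intervals cannot form, using the viscosity.

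To our knowledge, for no fixed $\gamma>1$ was it known that large smooth data away from vacuum admit even one global entropy solution without an open vacuum region.

In this paper, we prove that no such region appears in \emph{any} bounded entropy solution, when $1<\gamma<\gamma_0$. The constant $\gamma_0$ does not depend on the data. We give an algebraic lower bound for the mass in every interval (Theorem \ref{thm1}), and we show that the vacuum set has measure zero (Theorem \ref{thm2}).

Section 2 states the results and explains the ideas. Section 3 introduces the coordinates and the entropies, and Section 4 proves the key estimate. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 5 and 6.

\section{{\bf Main results and ideas}}
Let $c=\rho^\theta$ be the sound speed, and write
\beq\label{vars}
\theta=\frac{\gamma-1}2,\quad \beta=\frac\theta\gamma,\quad \eta=\frac c\theta,\quad p=\frac{\rho c^2}\gamma,\quad e=\frac{c^2}{2\gamma\theta}=\frac{\beta\eta^2}2 .
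\eeq
The Riemann invariants are $u\pm\eta$, and $e$ is the specific internal energy. Let $\nu$ be the probability measure on $(-1,1)$ with density proportional to $(1-z^2)^{\frac{3-\gamma}{2(\gamma-1)}}$. Its variance is $\beta$. The weak entropy pairs are
\[
E^\psi=\rho\int\psi(u+\eta z)\,d\nu(z),\qquad Q^\psi=\rho\int(u+cz)\,\psi(u+\eta z)\,d\nu(z).
\]
A \emph{bounded entropy solution} is a pair $\rho\geq0$, $u$ in $L^\infty((0,\infty)\times\R)$ such that
\beq\label{ent}
\partial_tE^\psi+\partial_yQ^\psi\le0\qquad\text{for every convex }\psi\in C^2(\R),
\eeq
in the sense of distributions, with the initial data included. The choices $\psi(\xi)=\pm1,\pm\xi$ give \eqref{euler}. Such a solution exists for every $\gamma>1$ and all bounded $\rho_0\ge0$, $u_0$ \cite{LPT,LPS}. We take $\rho$ weakly continuous in time.

We assume that vacuum is absent for a short initial time:
\beq\label{H}
\rho\ge\rho_*\quad\text{a.e. in }(0,t_*)\times\R,\qquad\text{for some }\rho_*,t_*>0 .
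\eeq
This is automatic if $\rho_0,u_0$ are bounded and Lipschitz and $\inf\rho_0>0$. Indeed, a Lipschitz solution then exists for a short time, and every bounded entropy solution agrees with it by the relative energy argument \cite{Dafermos}. The condition $\inf\rho_0>0$ alone would not suffice, since a jump in the data can open a vacuum at once.

\begin{theorem}\label{thm1}
There are absolute constants $\gamma_0>1$ and $C$ such that the following holds. Let $1<\gamma<\gamma_0$ and $N=C\log(1/\theta)$. Let $(\rho,u)$ be a bounded entropy solution of \eqref{euler} satisfying \eqref{H}. Then
\beq\label{main1}
\int_{y_0}^{y_0+\ell}\rho(t,y)\,dy\ \ge\ M_0\Big(\frac{\ell}{1+t}\Big)^N
\eeq
for all $t\ge0$, $y_0\in\R$ and $0<\ell\le1$. The constant $M_0>0$ depends only on $\gamma$, $\rho_*$, $t_*$ and $\|(\rho,u)\|_{L^\infty}$.
\end{theorem}

\begin{theorem}\label{thm2}
Under the assumptions of Theorem \ref{thm1}, $\rho>0$ almost everywhere in $(0,\infty)\times\R$.
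\end{theorem}

\begin{corollary}\label{cor}
Let $1<\gamma<\gamma_0$, and let $\tau_0,u_0$ be bounded and Lipschitz with $\inf\tau_0>0$. Then \eqref{psys} has a global weak solution with these data, satisfying the energy inequality, such that $u$ and $1/\tau$ are bounded and $\tau\in L^\infty_{loc}([0,\infty);L^1_{loc}(\R))$.
\end{corollary}

\begin{remark}
We do not prove a pointwise bound $\rho\ge m(t)>0$, and we do not expect the exponent $N$ to be sharp. The number $\gamma_0-1$ given by the proof is very small. The pointwise bound, and the case of general $\gamma$, are left open.
\end{remark}

The proofs use the impulse $\int p\,dt$ received by a particle in place of derivatives of the solution. Near a new vacuum, there would be particles whose remaining impulse is very small. The key step, Proposition \ref{key}, shows that the largest value of $e$ drops by a definite amount whenever the remaining impulse drops by a fixed factor, unless the pressure is already close to its time average. So the pressure decays too quickly to use up the impulse.

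Two mechanisms lie behind this step. First, a large value of $u+\eta$ can travel toward smaller remaining impulse only through dense gas. Second, when $\gamma$ is near one, dense gas passes through a very long range of densities as it expands, and receives impulse throughout that range. Hence only a small part of the impulse is delivered near the top density.

For Theorem \ref{thm2}, we apply the same estimate at all scales. Near a typical point of a vacuum set of positive measure, it would force the sound speed to decay faster than Theorem \ref{thm1} allows.

Several tools come from earlier work. The convex potential, the role of $\iint\rho p$, and the projective change of variables are as in Serre \cite{Serre1,Serre2}. The auxiliary function in Lemma \ref{sup} is an interaction potential in the spirit of Glimm \cite{Glimm} and Bony \cite{Bony}. Bounds on Riemann invariants were derived from integral smallness, by De Giorgi's method, in \cite{Golding}. The count of critical points in Section 4 is a local version of an inequality of \v Sver\'ak \cite{Sverak}.

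\smallskip
\noindent\emph{Conventions.} The constants $C$, $n$, $\ve_0,\ve_1,\dots$ are absolute. In particular, they do not depend on $\theta$. We always assume that $\theta$ is smaller than an absolute constant, which is chosen last. Bounds on $u$, $\eta$ or $e$ are meant almost everywhere in $\{\rho>0\}$.

\section{{\bf Equations and coordinates}}
We need to allow a time-dependent coefficient in the pressure. By a \emph{flow} we mean a locally bounded pair $\rho\ge0$, $u$ on a time slab, with infinite mass on every half-line, which satisfies \eqref{ent} in the interior with
\[
c=a(t)\rho^\theta .
\]
Here $a>0$ is smooth, and $\eta,p,e$ are still defined by \eqref{vars}. At fixed time,
\beq\label{de}
de=p\,\frac{d\rho}{\rho^2}=\frac{c^2}\gamma\,d\log\rho .
\eeq
We write $R(t,e)$ for the density at which the internal energy at time $t$ equals $e$. A solution satisfying \eqref{H} is a flow with $a=1$.

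\subsection{Potentials}
The two conservation laws give a function $\Phi\in C^{1,1}_{loc}$ with
\[
\Phi_{yy}=\rho,\qquad\Phi_{ty}=-\rho u,\qquad\Phi_{tt}=\rho u^2+p .
\]
It is convex, and $\det D^2\Phi=\rho p$. Set $x=\Phi_y$, $\Pi=-\Phi_t$ and $W=xy-\Phi$. Then
\beq\label{pot}
dx=\rho\,(dy-u\,dt),\qquad d\Pi=u\,dx-p\,dt,\qquad dW=y\,dx+\Pi\,dt .
\eeq
At fixed time, $\Pi$ and $W$ are constant on any interval where $x$ is constant. So they are continuous functions of $(t,x)$, even in the presence of vacuum. In these variables, $W(t,\cdot)$ is the Legendre transform of $\Phi(t,\cdot)$, $\partial_tW=\Pi$, and $\Pi$ is nonincreasing in $t$.

Suppose $F$ is locally Lipschitz in $(t,y)$ and depends only on $(t,x)$. Testing the mass equation with $F$ times a function of $x$ gives
\beq\label{stokes}
\int_{t'}^{t''}\!\!\int_{\{x'<x<x''\}}\rho\,(F_t+uF_y)\,dy\,dt=\int_{x'}^{x''}\big[F(t'',x)-F(t',x)\big]\,dx .
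\eeq

\subsection{The remaining impulse}
In this subsection $a=1$. Fix a point $P=(T,Y)$. For $X=(t,y)$ with $t<T$, define
\[
h=T-t,\qquad\zeta=\frac{Y-y}h,\qquad G(X)=\Phi(P)-\Phi(X)-\nabla\Phi(X)\cdot(P-X).
\]
Then $G\ge0$, $G=h\Pi+W-Yx+\Phi(P)$, and
\beq\label{dG}
dG=h(u-\zeta)\,dx-hp\,dt .
\eeq
We call the lines $\zeta=\text{const}$ \emph{rays}. Along almost every ray,
\beq\label{ray}
\frac{dG}{dt}=-h\big(\rho(u-\zeta)^2+p\big).
\eeq
Since $\Phi(T,\cdot)$ lies above the tangent plane at $X$,
\beq\label{coer}
G(X)\ge\int_Y^{Y'}\big(x(X)-x(T,y')\big)\,dy'\qquad\text{for every }Y'\in\R .
\eeq
In particular, $G\to\infty$ as $|y|\to\infty$. We set
\[
\mu(h)=\min_yG(T-h,y).
\]
By \eqref{ray}, $\mu$ is nondecreasing.

\begin{lemma}\label{proj}
The variables
\[
t'=1/h,\qquad y'=-\zeta,\qquad\rho'=h\rho,\qquad u'=h(u-\zeta)
\]
define a flow with $a(t')=(t')^{\theta-1}$. It has $\eta'=h\eta$, $p'=h^3p$, $x'=x$ and $\Pi'=G$.
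\end{lemma}

\begin{proof}
Let $\Psi(t,y,\xi)$ be $C^2$ and convex in $\xi$. Apply \eqref{ent} to $\Psi(X_0,\cdot)$, with the test function multiplied by a mollifier centered at $X_0$. Integrating in $X_0$ and letting the mollifier shrink, we obtain
\[
\partial_tE^\Psi+\partial_yQ^\Psi\le\rho\int\big(\Psi_t+(u+cz)\Psi_y\big)(t,y,u+\eta z)\,d\nu .
\]
For $\Psi=\psi(h\xi+y-Y)$, the right side is $-(1-\theta)\rho\eta\int z\,\psi'(u'+\eta'z)\,d\nu$. This is nonpositive, because $\psi'$ is nondecreasing. Moreover,
\[
\rho'(dy'-u'dt')=\rho(dy-u\,dt),\qquad\rho'c'\,dt'=\rho c\,dt .
\]
So the form $E^\Psi dy-Q^\Psi dt$ equals $E^\psi dy'-Q^\psi dt'$, computed in the new variables. The change of variables preserves orientation, and \eqref{ent} follows. Finally, \eqref{dG} reads $dG=u'dx-p'dt'$.
\end{proof}

\subsection{Exponential entropies}
Let $I(s)=\int\exp(sz)\,d\nu$ and $j=I'/I$. For $b>0$, the choice $\psi(\xi)=\exp(\pm b\xi)$ gives
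\beq\label{exp}
\partial_tE_\pm+\partial_y(v_\pm E_\pm)\le0,\quad E_\pm=\rho\exp(\pm bu)I(b\eta),\quad v_\pm=u\pm c\,j(b\eta).
\eeq
With $\omega_b=\beta\eta/j(b\eta)$, we have
\beq\label{omega}
\rho(v_\pm-u)=\pm\frac p{\omega_b},\qquad\frac{d}{de}\log I(b\eta)=\frac b{\omega_b},\qquad\frac1b\le\omega_b\le\frac1b+c .
\eeq
The two identities follow from \eqref{vars}. For the inequalities, note that $I$ is a normalized Bessel function. It satisfies $I''+(\beta^{-1}-1)I'/s=I$, and $I(s)=\prod_k(1+s^2/s_k^2)$ with real $s_k$. By the product formula, $j(s)/s$ decreases from its value $\beta$ at $s=0$. Thus $j\le\beta s$ and $j'\le j/s$. The differential equation then gives $1-j^2\le j/(\beta s)$. Since $0<j<1$, we get $1\le\beta s/j\le1+\beta s$, as required.

\section{{\bf The key estimate}}
Consider a flow for $t_0\le t\le t_1$. Fix $w,\delta>0$, $\alpha,\kappa\ge0$ and $x_0\in\R$. Let $\varpi(t)$ be an affine function with $\varpi'=-\kappa$ and $\frac12\le\varpi\le1$ on $[t_0,t_1]$. Define
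\beq\label{Theta}
\Theta_0=\varpi\Pi+\kappa W-\alpha t+\text{const},\qquad\Theta=\Theta_0+w|x-x_0| .
\eeq
These are functions of $(t,x)$, nonincreasing in $t$.

A \emph{basin with ceiling} $\bar e$ is a bounded union $S$ of connected components of $\{t_0<t<t_1,\ \Theta<4\delta\}$ such that:
\begin{itemize}
\item[(B1)] $\Theta\ge4\delta$ on $\overline S\cap\{t=t_0\}$, and $\Theta_0\ge-20\delta$ in $S$;
\item[(B2)] $\kappa|y|\le w$ and $\alpha|y|\le\delta w$ in $S$;
\item[(B3)] $e\le\bar e$ in $S$, and $\bar c:=(2\gamma\theta\bar e)^{1/2}\le w/4$.
\end{itemize}

\begin{proposition}\label{key}
There is an absolute constant $n$ with the following property. Let $S$ be a basin with ceiling $\bar e>nw^2$, and put $\lambda_0(t)=R(t,\bar e-nw^2)$. Let $t_2\le t_1$. Suppose that for each $t\in(t_0,t_2)$ there is $H>0$ such that
\beq\label{hyp}
t+H\le t_1,\qquad\delta\le w^2H\lambda_0(t),\qquad\alpha\le p(t,\lambda_0(t)),
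\eeq
and $a^{1/\theta}$ varies by a factor at most $2$ on $[t-H,t+H]\cap[t_0,t_1]$. Then
\beq\label{concl}
\tfrac\beta2\big(|u|+\eta\big)^2\le\bar e-w^2\qquad\text{in }S\cap\{\Theta<0,\ t<t_2\}.
\eeq
In particular, $e\le\bar e-w^2$ there.
\end{proposition}

In the rest of this section we take $w=\delta=1$. This is achieved by dividing $y$, $u$ and $c$ by $w$, and multiplying $\rho$ by $w^2/\delta$. Sets such as $\{\Theta<1\}$ are understood as subsets of $S$. By \eqref{pot} and (B2),
\beq\label{dTheta}
d\Theta=(\varpi u+\chi)\,dx-(\varpi p+\alpha)\,dt,\qquad|\chi|\le2\quad\text{in }S .
\eeq
By (B1), $\Theta\geq-20$ and $|x-x_0|\le24$ in $S$. So \eqref{stokes}, with $F=(4-\Theta)\one_S$, gives
\beq\label{area}
\iint_S\rho(p+\alpha)\,dy\,dt\le C .
\eeq
Let $\bar\eta=\bar c/\theta$ and $J_b=I(b\eta)/I(b\bar\eta)$. For $0<b\le1$, \eqref{omega} and (B3) give
\beq\label{J}
\exp\big(-b^2(\bar e-e)\big)\le J_b\le\exp\big(-\tfrac45b^2(\bar e-e)\big)\qquad\text{in }S .
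\eeq

\subsection{Consequences of the entropy inequalities}
\begin{lemma}\label{mom}
For every basin and every $0<b\le1$,
\begin{multline}\label{moments}
\operatorname*{ess\,sup}_t\int_{\{\Theta\le2\}}\rho\exp(b|u|)J_b\,dy+\iint_{\{\Theta\le2\}}\exp(b|u|)J_b\,\rho p\,dy\,dt\\
\le C\iint_S\rho(p+\alpha)\,dy\,dt .
\end{multline}
Moreover, if $0<e'\le\bar e$ and $b^2(\bar e-e')\le L$, then
\beq\label{energy}
b^2(\rho u^2+p)\le C_L\big(\rho+R(t,e')+\rho\exp(b|u|)J_b\big)\qquad\text{in }S,
\eeq
where $C_L$ depends only on $L$.
\end{lemma}

\begin{proof}
Put $\Theta_\pm=\Theta\pm\alpha by/12$, so that $|\Theta_\pm-\Theta|\le\frac1{12}$ in $S$. With $\partial_\pm=\partial_t+v_\pm\partial_y$,
\beq\label{Dpm}
\partial_\pm\Theta_\pm=\pm\frac p{\omega_b}(\varpi u+\chi)-\varpi p+\alpha\Big(\pm\frac{bv_\pm}{12}-1\Big).
\eeq
Here $1/b\le\omega_b\le2/b$ and $\pm v_\pm\ge\pm u$. So $\partial_\pm\Theta_\pm\ge p$ when $\pm bu\ge12$. In all cases, $p-\partial_\pm\Theta_\pm\le C(1+b|u|)(p+\alpha)$. Hence
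\[
\exp(\pm bu)\,(p-\partial_\pm\Theta_\pm)\le C(p+\alpha).
\]
For $l\le3$, the function $(l-\Theta_\pm)_+\one_S$ is Lipschitz on the slab and vanishes near $t=t_0$. Therefore, by \eqref{exp},
\[
f_\pm=(l-\Theta_\pm)_+\one_S\,\rho\exp(\pm bu)J_b
\]
satisfies
\beq\label{cacc}
\partial_tf_\pm+\partial_y(v_\pm f_\pm)\le\one_{\{\Theta_\pm<l\}}\,\rho J_b\big(C(p+\alpha)-p\exp(\pm bu)\big).
\eeq
Integrating with $l=3$, and using $J_b\le1$, gives \eqref{moments}.

Next let $\lambda=R(t,e')$. By \eqref{de} and \eqref{J}, $J_b\ge\exp(-L)\min(1,\rho/\lambda)$. If $b^2\rho u^2>\rho+\lambda$, this minimum is at least $(bu)^{-2}$. In that case $\exp(b|u|)J_b\ge C_L^{-1}b^2u^2$. Since also $p\le\rho$, \eqref{energy} follows.
\end{proof}

The next lemma turns an integral bound into a bound on the Riemann invariants.

\begin{lemma}\label{sup}
There is $\ve_0>0$ with the following property. Let $S$ be a basin with $\bar e\ge4$, such that $\alpha\le p$ at the points of $S$ where $e\ge\bar e-4$. If
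\beq\label{small}
\iint_{\{\Theta<1\}}J_1\,\rho(p+\alpha)\,dy\,dt\le\ve_0,
\eeq
then $|u|+\eta\le k$ in $\{\Theta<0\}$, where $k>0$ is given by $\beta k^2/2=\bar e-1$.
\end{lemma}

\begin{proof}
By reflection, it suffices to bound $u+\eta$. Take $\Theta_\pm$, $v_-$ and $f_-$ from the previous proof, with $b=1$ and $l=\frac34$. By \eqref{cacc}, $\partial_tf_-+\partial_y(v_-f_-)\le g$, where $g\ge0$ and $\iint g\le C\ve_0$. Define
\[
M(t,y)=\int_y^\infty f_-(t,y')\,dy'+\int_t^{t_1}\!\!\int_\R g .
\]
Then, in the sense of distributions,
\beq\label{M}
0\le M\le C\ve_0,\qquad M_y=-f_-,\qquad M_t\le v_-f_- .
\eeq

Now let $b\ge1$ be arbitrary, and put $v=u+cj(b\eta)$ and $D=\partial_t+v\partial_y$. We claim that, with $C_1$ independent of $b$,
\beq\label{claim}
-D\Theta_+\le C_1(v-v_-)f_-\qquad\text{in }\{\Theta<\tfrac12,\ u+\eta>k\}.
\eeq
As in \eqref{Dpm},
\[
D\Theta_+=\frac p{\omega_b}(\varpi u+\chi)-\varpi p+\alpha\Big(\frac v{12}-1\Big),\qquad\omega_b\le2 .
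\]
This is nonnegative if $u\ge12$. If $u<12$, then $\eta>k-12$, so $e\ge\bar e-1-12\beta k\ge\bar e-4$. Hence $\alpha\le p$ and $J_1\ge\exp(-4)$. It follows that
\[
-D\Theta_+\le C(1+|u|)\Big(\frac p{\omega_b}+p\Big),\qquad(v-v_-)f_-\ge\frac{\exp(-u-4)}6\Big(\frac p{\omega_b}+\frac p{\omega_1}\Big).
\]
This proves \eqref{claim}.

Choose $\ve_0$ so that $C_1M\le\frac18$. Let $M^r$ be a mollification of $M$ at scale $r$, and set
\[
\varphi=\big(\tfrac14-\Theta_++C_1M^r\big)_+\one_S .
\]
This function is supported in $\{\Theta<\frac12\}$, and is at least $\frac16$ in $\{\Theta<0\}$. By \eqref{M}, where $\varphi>0$,
\[
D\varphi\le-D\Theta_++C_1\big((v_-f_-)^r-vf_-^r\big).
\]
The right side is bounded uniformly in $b$ and $r$. As $r\to0$, it converges almost everywhere, and by \eqref{claim} its limit is nonpositive in $\{\Theta<\frac12,\ u+\eta>k\}$.

Use $\varphi$ as a test function for the entropy $f=\rho\exp(b(u-k))I(b\eta)$. Where $u+\eta\le k$, we have $f\le\rho$. Letting $r\to0$, we find that $\iint_{\{\Theta<0\}}f$ is bounded independently of $b$. Since $b^{-1}\log I(b\eta)\to\eta$ as $b\to\infty$, this forces $u+\eta\le k$ in $\{\Theta<0\}$.
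\end{proof}

\subsection{Proof of Proposition \ref{key}}
We apply Lemma \ref{sup} to $S\cap\{t<t_2\}$. By \eqref{hyp}, $\alpha\le p$ in this set wherever $e\ge\bar e-n$. Write $d\cA=\rho p\,dy\,dt$ and
\[
\mathcal H=\{\Theta<1,\ t<t_2,\ e\ge\bar e-K\}.
\]
For $n\ge K$, \eqref{area} and \eqref{J} bound the integral in \eqref{small} by $2\cA(\mathcal H)+C\exp(-4K/5)$. Fix $K\geq4$ so that the second term is at most $\ve_0/2$. It remains to prove that
\beq\label{goal}
\cA(\mathcal H)\le\ve_0/4 .
\eeq
We use two parameters $q_0$ and $U$. In Steps 1--3, $U$ is large depending on $K$ and $q_0$, and $n\ge8U^2$ is large depending on $U$.

Fix $(t,y)\in\mathcal H$ and the corresponding $H$. Put
\[
\lambda_3=R(t,\bar e-3U^2),\qquad s_0=\frac{10}{U\lambda_3},\qquad L=U^3s_0 .
\]
Since $\lambda_0(t)\le\lambda_3$, \eqref{hyp} gives $s_0\le H/2$ and $\alpha s_0\le10/U$.

\smallskip
\noindent\emph{Step 1. Mass does not concentrate near $(t,y)$.}
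Let $Z\subset S$ be a closed interval of length at most $2L$, at a time $t'$ with $|t'-t|\le s_0$. We claim that its mass is bounded by a quantity depending only on $U$ and $n$, which tends to zero as $n\to\infty$.

Suppose that $x(Z)$ contains $[\bar x-2m,\bar x+2m]$, with $0<m\le1$. Since $\Theta$ is nonincreasing at fixed $x$, these particles remain in $S$ until time $t_1$. Consider
\[
\Delta(s)=W(s,\bar x+2m)+W(s,\bar x-2m)-2W(s,\bar x)\ge0 .
\]
We have $\Delta(t')\le4mL$. By \eqref{Theta}, $\varpi\Delta'+\kappa\Delta$ is the corresponding second difference of $\Theta_0$, which is at most $48$. Hence $\Delta(t'+s)\le96(L+s)$.

The interval $\{|x-\bar x|<m\}$ has length at most $\Delta/m$. So its mean density at time $t'+s$ is at least
\[
r(s)=\frac{m^2}{48(L+s)}.
\]
By Jensen's inequality, the integral of $\rho p$ over this interval is at least $2m\,p(t'+s,r(s))$. By \eqref{stokes} with $F=\Theta$, its time integral is at most $Cm$. Using the assumption on $a$, and then \eqref{de}, we obtain
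\[
C\ge\int_0^{H/2}p(t,r(s))\,ds=\frac{m^2}{48}\big[e(t,r(0))-e(t,r(H/2))\big].
\]
Now $r(H/2)\le1/H\le\lambda_0(t)$ and $r(0)=\lambda_3m^2/(480U^2)$. By \eqref{de} again,
\[
n\le3U^2+\log(480U^2/m^2)+C/m^2 .
\]
This proves the claim.

\smallskip
\noindent\emph{Step 2. The potentials vary little near $(t,y)$.}
We claim that the rectangle
\[
\{(t',y'):\ |t'-t|\le s_0,\ |y'-y|\le L\}
\]
lies in $\{\Theta<2\}$, and that $x$ and $\Pi$ have oscillation at most $\frac12$ on it.

Suppose $|t'-t|\le s_0$, $(t',y)\in S$ and $\Theta(t',y)\le\frac32$. At time $t'$, let $Z$ be the largest subinterval of $[y-L,y+L]$ which contains $y$ and on which $\Theta\le2$. Use Lemma \ref{mom} with $b=1/U$ and $e'=\bar e-4U^2$. By \eqref{de}, $R(t',e')L\le20U^2\exp(-16U^2)\le1$. So, for almost every such $t'$,
\[
\int_Z(\rho u^2+p)\,dy'\le CU^2 .
\]
By Step 1 and the Cauchy--Schwarz inequality, $\int_Z\rho(1+|u|)\,dy'\le1/U$ if $n$ is large. Thus $x$, $\Pi$ and $\Theta$ have oscillation at most $2/U$ on $Z$. In particular, $Z=[y-L,y+L]$.

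By \eqref{pot} and \eqref{dTheta}, the means of these three functions over $[y-L,y+L]$ have time derivatives bounded by $CU^2/L+\alpha$. Within time $s_0$, they change by at most $C/U$. Since $\Theta(t,y)<1$, a continuity argument in $t'$, forward and backward, proves the claim. The rectangle cannot reach $t=t_0$, by (B1).

\smallskip
\noindent\emph{Step 3. Counting critical points.}
In this step, discs and derivatives refer to the variables $(Ut,y)$. Let $\sigma_1\ge\sigma_2\ge0$ be the eigenvalues of $D^2\Phi$, and let $q=2+u^2/U^2$. In $S$,
\[
\sigma_1\sigma_2=\frac{\rho p}{U^2},\qquad\sigma_1\le\rho q,\qquad\sigma_2\ge\frac p{U^2q}.
\]
Fix $\vartheta\in[\bar e-3U^2,\bar e-2U^2]$. For $(t,y)\in\mathcal H$, let $\lambda=R(t,\vartheta)$, and let $B$ be the disc of radius $10/\lambda$ centered at this point. It lies in the rectangle of Step 2. On $B$, the function $R(\cdot,\vartheta)$ stays within a factor $2$ of $\lambda$.

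At a point of $B$ where $e\ge\bar e-U^2$, we have $c^2\ge\bar c^2/2$ and, by \eqref{de}, $\rho\ge\frac\lambda2\exp(U^2/\bar c^2)$. Since $U^2/\bar c^2\geq16U^2$ is large,
\beq\label{hot}
\sigma_2\ge\frac{\lambda\,\bar c^2}{8q_0U^2}\exp\Big(\frac{U^2}{\bar c^2}\Big)\ge2\lambda\qquad\text{in }B\cap\{e\ge\bar e-U^2,\ q\le q_0\}.
\eeq
In particular, this holds in $B\cap\mathcal H'$, where $\mathcal H'=\mathcal H\cap\{q\le q_0\}$.

Consider the Lipschitz map $F(X)=\lambda X-\nabla\Phi(X)$ and a value $\xi\in F(\frac1{10}B)$. By Step 2, $\nabla\Phi$ has oscillation at most $1$ on $B$. So $F-\xi$ points strictly outward on $\partial B$. Consequently $F$ has degree one at $\xi$, and the function $\lambda|X|^2/2-\Phi(X)-\xi\cdot X$ attains its minimum over $\overline B$ in the interior.

For almost every $\xi$, there are finitely many preimages, at each of which $DF=\lambda-D^2\Phi$ exists and is invertible. The degree is the sum of the signs of $\det DF$ at these points. One preimage is the minimum, where $\sigma_1<\lambda$. Hence the number of preimages with $\sigma_2>\lambda$ is at most the number with $\sigma_2<\lambda<\sigma_1$. The area formula and \eqref{hot} give
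\beq\label{morse}
\frac1{4U^2}\,\cA\big(\mathcal H'\cap\tfrac1{10}B\big)\le\iint_{B\cap\{\sigma_2<\lambda<\sigma_1\}}\lambda\sigma_1\,dy\,dt .
\eeq
By \eqref{hot}, the domain of the last integral is contained in
\[
\mathcal N=\{\Theta<2\}\cap\{2\rho q\ge R(t,\bar e-3U^2)\}\cap\big(\{e<\bar e-U^2\}\cup\{q>q_0\}\big).
\]

The radii of two intersecting discs $B$ differ by a factor at most $4$. Choose a maximal disjoint family of discs $\frac1{50}B$. The corresponding discs $\frac1{10}B$ cover $\mathcal H$, and the discs $B$ have bounded overlap. Summing \eqref{morse},
\[
U^{-2}\cA(\mathcal H')\le C\iint_{\mathcal N}\rho q\,R(t,\vartheta)\,\one_{\{R(t,\vartheta)\le2\rho q\}}\,dy\,dt .
\]
Integrate in $\vartheta$ against $d\log R=d\vartheta/(2\theta\vartheta)$. This measure has total mass at least $U^2/\bar c^2$. We obtain
\beq\label{band0}
\cA(\mathcal H')\le C\bar c^2\iint_{\mathcal N}\rho^2q^2\,dy\,dt\le C\int_{\mathcal N}\frac{\bar c^2}{c^2}\,q^2\,d\cA .
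\eeq

\smallskip
\noindent\emph{Step 4. Choice of $U$.}
In $\mathcal N$, \eqref{de} and \eqref{J} give
\[
\bar c^2/c^2\le4q,\qquad e\ge\bar e-3U^2-\log(2q),\qquad J_{1/U}\ge1/(Cq).
\]
So $e>\bar e-4U^2$ in $\mathcal N\cap\{q\le q_0\}$. On $\mathcal N\cap\{q>q_0\}$ we use \eqref{moments} with $b=1/U$. We do the same on $\mathcal H\setminus\mathcal H'$, where $J_{1/U}\ge\exp(-1)$. Then \eqref{band0} gives
\[
\cA(\mathcal H)\le Cq_0^3\,\cA\big(S\cap\{U^2<\bar e-e<4U^2\}\big)+C\sup_{q\ge q_0}q^4\exp\big(-\sqrt{q-2}\,\big).
\]
Fix $q_0$ so that the last term is at most $\ve_0/8$. Next fix an admissible value $U_0$ of $U$. The sets in the first term are disjoint for $U=2^iU_0$, $1\le i\le i_0$. By \eqref{area}, if $i_0$ is a large absolute constant, the first term is at most $\ve_0/8$ for one of these values. Finally, fix $n$ large enough for all these values of $U$. This proves \eqref{goal}, and hence the proposition. \qed

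\section{{\bf Lower bound of density: The proof of Theorem \ref{thm1}}}
We return to a solution satisfying \eqref{H}. Fix $P=(T,Y)$, and use the notation of Section 3.2. Let
\[
\eta_*(p)=(\gamma p)^\beta/\theta
\]
be the value of $\eta$ at pressure $p$, and put $\ve_1=1/(4n)$. We apply Proposition \ref{key} twice, first in the projective variables and then in the original ones.

\begin{lemma}\label{cool}
Let $0<h''<h'\le T$, $\delta,A>0$, $\alpha\ge0$, and $\Theta_0=G-\alpha/h+\text{\rm const}$. Suppose that $\Theta_0\ge4\delta$ when $h=h'$, and $\Theta_0\ge-20\delta$ when $h''<h<h'$. Let $\Omega=\{h''<h<h',\ \Theta_0<4\delta\}$. Suppose that $h\eta\le A$ in $\Omega$, and
\beq\label{coolhyp}
h'\eta_*\big(\delta/h'^2\big)\le\frac A2,\qquad\alpha\le\frac{\delta h''}\theta,\qquad\alpha\operatorname*{osc}_\Omega\zeta\le\theta^{2/3}A\delta .
\eeq
Then
\[
h\big(|u-\zeta|+\eta\big)\le(1-\ve_1)A\qquad\text{in }\{\Theta_0<0,\ (1+\theta^2)h''<h<h'\}.
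\]
\end{lemma}

\begin{proof}
Use the flow of Lemma \ref{proj}, translated in $y'$ so that $y'=0$ somewhere in $\Omega$. Take
\[
\varpi=1,\qquad\kappa=0,\qquad\bar e=\beta A^2/2,\qquad w^2=\bar e/(2n),\qquad H=\theta^2t' .
\]
For small $\theta$, we have $\bar c\le w/4$ and $w\ge\theta^{2/3}A$. So $\{\Theta<4\delta\}$ is a basin for every $x_0$. The condition on $a^{1/\theta}=(t')^{1-1/\theta}$ also holds.

The density $\lambda_0$ corresponds to $h\eta=A/\sqrt2$. The function $h\eta_*(\delta/h^2)$ is increasing in $h$. So, by \eqref{coolhyp}, the pressure $p'=h^3p$ at the density $\lambda_0$ is at least $2^{1/(2\beta)}\delta h$. Therefore $p'\ge\alpha$ and $w^2H\lambda_0\ge\theta^2p'/h\ge\delta$. This is \eqref{hyp}. The lemma follows from \eqref{concl}, by letting $x_0$ vary.
\end{proof}

For $s>0$, define
\[
A(s)=\operatorname*{ess\,sup}_{\{G<s,\ 0<t<T,\ \rho>0\}}h\big(|u-\zeta|+\eta\big).
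\]
It is finite by \eqref{coer}. If $0<s\le\mu(h')$, apply Lemma \ref{cool} with $\delta=s/5$, $\alpha=0$, $\Theta_0=G-\delta$ and $h''\to0$. This gives
\beq\label{Adecay}
A(s/5)\le\max\big\{(1-\ve_1)A(s),\ 2h'\eta_*\big(\mu(h')/h'^2\big)\big\}.
\eeq
The next lemma limits the decrease of $\mu$ over a short time.

\begin{lemma}\label{window}
There is $\ve_2\in(0,1)$ such that, if $0<h_0\le T$ and $\bar\mu=\mu(h_0)>0$, then
\[
\mu\big((1-\ve_2)h_0\big)\ge\bar\mu\,\Big(2+\frac{A(\bar\mu)}{\theta h_0\,\eta_*(\bar\mu/h_0^2)}\Big)^{-C}.
\]
\end{lemma}

\begin{proof}
We will choose absolute constants $\ve_3\le\frac12$, then $\Lambda\ge8$, and then $\ve_2$. For $i\ge0$, put
\[
g_i=5^{-i-1}\bar\mu,\qquad\delta_i=\frac{g_i}{5h_0},\qquad w_i=\Big(1-\frac1{2n}\Big)^{i/2}\frac{2A(\bar\mu)}{h_0}.
\]
Let $\rho_i,c_i,e_i$ be the values of $\rho,c,e$ at pressure $g_i/h_0^2$. For small $\theta$, the ratio $c_i/w_i$ grows by a factor at least $1+1/(8n)$ at each step. Let $i_*$ be the first index with $w_i\le\Lambda c_i$. Then
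\beq\label{istar}
i_*\le C\log\Big(2+\frac{A(\bar\mu)}{\theta h_0\,\eta_*(\bar\mu/h_0^2)}\Big).
\eeq
Define times $T_0=T-h_0+\ve_3h_0$ and $T_{i+1}=T_i-H_i$, where $H_i=h_0c_i^2/w_i^2$. Since $\sum_{i<i_*}H_i\le Ch_0/\Lambda^2$, we can choose $\Lambda$ so that $T_{i_*}\ge T-h_0+\ve_3h_0/2$. Let
\[
\Theta^i=\frac G{h_0}-\delta_i+w_i|x-x_0|,\qquad S_i(x_0)=\{T-h_0<t<T_i,\ \Theta^i<4\delta_i\}.
\]
We prove by induction that, for $i\le i_*$:
\begin{itemize}
\item[(a$_i$)] $e\le e_i+nw_i^2$ in $\{G<g_i,\ t<T_i\}$;
\item[(b$_i$)] for every $x_0$, the set $\zeta(S_i(x_0))\subset\R$ has measure at most $w_i$.
\end{itemize}

We start with an observation. Let $F=G/h_0+w|x-x_0|$ and $t'\le T_0$, and suppose $s_1<s_2\le\bar\mu/h_0$. By \eqref{ray}, along almost every ray and for $t>T-h_0$,
\[
\frac{dF}{dt}\ge-\big(2\rho(u-\zeta)^2+p+\rho w^2\big).
\]
On a ray which meets $\{F<s_1,\ t<t'\}$, the function $F$ descends from $s_2$ to $s_1$ after time $T-h_0$. Integrating over these rays gives
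\beq\label{holes}
\big|\zeta\big(\{F<s_1,\,t<t'\}\big)\big|\le\frac C{h_0(s_2-s_1)}\iint_{\{F<s_2,\,t<t'\}}\big(\rho(u-\zeta)^2+p+\rho w^2\big).
\eeq

In $\{G<\bar\mu,\ t<T_0\}$ we have $|u-\zeta|+\eta\le w_0$. This gives (a$_0$). Use \eqref{holes} with $w=w_0$, $s_1=5\delta_0$ and $s_2=25\delta_0$. At each time, $\{F<s_2\}$ has mass at most $50\delta_0/w_0$. So the right side is at most $C\ve_3w_0$, and (b$_0$) holds if $\ve_3$ is small.

Assume (a$_i$) and (b$_i$), with $i<i_*$. Let $S$ be a connected component of $S_i(x_0)$. By (b$_i$), there is $k$ with $|\zeta-k|\le w_i$ in $S$. Pass to the Galilean frame in which $k=0$ and $Y=0$. Then $\Theta^i$ has the form \eqref{Theta}, with $\varpi=h/h_0$, $\kappa=1/h_0$ and $\alpha=0$. The set $S$ is a basin with ceiling $\bar e=e_i+nw_i^2$, because
\[
\bar c^2=c_i^2+2\gamma\theta nw_i^2\le w_i^2/16 .
\]
Moreover, $\lambda_0=\rho_i$ and $w_i^2H_i\rho_i=5\gamma\delta_i$. So Proposition \ref{key} applies with $H=H_i$ and $t_2=T_{i+1}$. Varying $S$ and $x_0$, we obtain
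\[
e\le e_i+(n-1)w_i^2\qquad\text{in }\{G<g_{i+1},\ t<T_{i+1}\}.
\]
Since $e_i-e_{i+1}\le c_i^2\log5\le w_i^2/2$, this gives (a$_{i+1}$).

Next use Lemma \ref{mom} in each component, with $b=1$ in the normalized variables. Take for $e'$ the energy at the density $\lambda=\delta_i/(w_i^2h_0)$. By \eqref{de},
\[
0\le\bar e-e'\le nw_i^2+c_i^2\log(5\gamma w_i^2/c_i^2)\le(n+3)w_i^2 .
\]
At each time, $S_i(x_0)$ has mass at most $10\delta_i/w_i$ and length at most $w_ih_0$. The proof of \eqref{area} applies to the whole of $S_i(x_0)$, and gives $\iint_{S_i(x_0)}\rho p\le C\delta_i^2/w_i$. Summing \eqref{energy} and \eqref{moments} over the components, we get for almost every $t<T_i$
\[
\int_{\{\Theta^i\le2\delta_i\}}\big(\rho(u-\zeta)^2+p+\rho w_i^2\big)\,dy\le Cw_i^2\Big(\frac{\delta_i}{w_i}+\lambda w_ih_0\Big)\le Cw_i\delta_i .
\]
Since $w_i\le2w_{i+1}$, we have $S_{i+1}(x_0)\subset\{\Theta^i<\delta_i\}$. Now \eqref{holes}, with $w=w_i$, $s_1=2\delta_i$ and $s_2=3\delta_i$, gives $|\zeta(S_{i+1}(x_0))|\le C\ve_3w_i$. This is (b$_{i+1}$) if $\ve_3$ is small. The induction is complete.

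Let $i=i_*$. By (a$_i$), $e\le e_i+n\Lambda^2c_i^2$ in $\{G<g_i,\ t<T_i\}$. By \eqref{de}, $p\le Cg_i/h_0^2$ there. Apply \eqref{stokes} to $(g_i-G)_+$, using \eqref{dG}, and shrink the mass interval. If $\ve_2<\ve_3/2$, we find that $g_i-G\le C\ve_2g_i$ at time $T-h_0+\ve_2h_0$. For small $\ve_2$, this gives $\mu((1-\ve_2)h_0)\ge g_{i_*}/2$. The lemma follows from \eqref{istar}.
\end{proof}

\paragraph{{\bf Proof of Theorem \ref{thm1}}}
By \eqref{H}, we only need to consider times $T\ge t_*$. In this proof, $C'$ and $c'$ denote positive constants with the same dependence as $M_0$. Put
\[
h_j=(1-\ve_2)^jT,\quad\mu_j=\mu(h_j),\quad\eta_j=\eta_*\Big(\frac{\mu_j}{h_j^2}\Big),\quad Z_j=\log\max\Big\{\frac{A(\mu_j)}{h_j\eta_j},2\Big\}.
\]

By \eqref{dG}, \eqref{stokes} and \eqref{H}, $\mu_0\ge c'T$. Also $\mu_0\le G(0,Y)\le C'T^2$. By \eqref{coer}, $G\ge(x-x(P))^2/(2\sup\rho)$. Thus $|x-x(P)|\le C'T$ in $\{G<\mu_0\}$. Since $|x_t|\le C'$ and $x_y(0,\cdot)\ge\rho_*$, also $|y-Y|\le C'T$ there. Hence
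\beq\label{Z0}
A(\mu_0)\le C'T,\qquad Z_0\le C'+\beta\log T .
\eeq

By Lemma \ref{window}, all $\mu_j$ are positive, and $m_j=\log(\mu_j/\mu_{j+1})$ satisfies
\beq\label{mj}
m_j\le C_2\big(Z_j+\log(1/\theta)\big)
\eeq
with an absolute constant $C_2$. Iterate \eqref{Adecay}, with $h'=h_j$, from the level $\mu_j$ down to $\mu_{j+1}$. Since $h_{j+1}\eta_{j+1}\ge(1-\ve_2)h_j\eta_j\exp(-\beta m_j)$, we get
\[
Z_{j+1}\le Z_j-\min\{b_0m_j,Z_j\}+\beta m_j+C,\qquad b_0=\ve_1/\log5 .
\]
Let $b_1=\min\{b_0,1/C_2\}$. By \eqref{mj}, the minimum above is at least $b_1m_j-\log(1/\theta)$. For $\beta\le b_1/2$, it follows that
\[
\tfrac12b_1m_j\le Z_j-Z_{j+1}+C\log(1/\theta).
\]
Summing, we obtain $\mu_j\ge\mu_0\exp(-CZ_0)\,\theta^{Cj}$. By \eqref{Z0}, $\mu_0\exp(-CZ_0)\ge c'T^{1-C\beta}\ge c'$. Since $\mu$ is monotone,
\beq\label{mulower}
\mu(h)\ge c'(h/T)^N\qquad\text{for }0<h\le T,\quad N=C\log(1/\theta).
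\eeq
This holds for every $Y$.

Finally, let $J$ be an interval of length $\ell\le1$, with mass $m$ at time $T$. Take $h=c'\ell$, with $c'$ so small that $h\le t_*$ and $h\sup|u|\le\ell/4$. Then the middle half of $J$ has mass at most $m$ at all times in $[T-h,T]$. Integrate \eqref{ray} along the vertical ray, and then over $Y$ in the middle half of $J$. Since $\rho u^2+p\le C'\rho$, \eqref{mulower} gives
\[
c'\ell\,(h/T)^N\le C'h^2m .
\]
This implies \eqref{main1}. \qed

\section{{\bf Absence of vacuum: The proof of Theorem \ref{thm2}}}
A \emph{cell} is a parallelogram
\[
\cC=\{t_0<t<t_0+d,\ \ y_0<y-k(t-t_0)<y_0+Vd\}
\]
in which $|u-k|+\eta\le V$. We call $d$ its height and $Vd$ its width. Let $\bar\rho$ be the mean of $\rho$ over $\cC$. It is positive by Theorem \ref{thm1}. Define
\[
\cL(\cC)=\log\bar\rho+\frac1\theta\log V-2N\log(Vd).
\]
We have $V\ge\bar\rho^{\,\theta}$. So, by Theorem \ref{thm1}, $\cL$ is bounded below on the cells of width at most one in any bounded time interval.

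We call a cell \emph{dense} if $\bar\rho^{\,\theta}/\theta\ge V/4$. In a dense cell, $\rho\le4^{1/\theta}\bar\rho$, and therefore
\beq\label{dense}
|\cC\cap\{\rho>0\}|\ge4^{-1/\theta}|\cC| .
\eeq
We first state the key lemma and deduce the theorem from it.

\begin{lemma}\label{split}
Every cell $\cC$ which is not dense has a countable partition, up to a null set, into cells $\cC'$ of at most half its height and width, such that
\beq\label{drift}
\sum_{\cC'}\frac{|\cC'|}{|\cC|}\,\cL(\cC')\le\cL(\cC)-1 .
\eeq
\end{lemma}

\paragraph{{\bf Proof of Theorem \ref{thm2}}}
The half-plane can be tiled by cells of width at most one, with $k=0$ and $V=\sup(|u|+\eta)$. Fix one of them, and subdivide it repeatedly. Split each dense cell into four equal cells, and split every other cell by Lemma \ref{split}.

Almost every point lies in a nested sequence of cells. Their diameters tend to zero, since $|k|\le\sup|u|+V$. By \eqref{drift} and the lower bound on $\cL$, the expected number of steps from any given cell to a dense one is finite. Thus almost every point lies in infinitely many dense cells.

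By the martingale convergence theorem, the proportion of $\{\rho>0\}$ in these nested cells converges almost everywhere to $\one_{\{\rho>0\}}$. By \eqref{dense}, the limit is not zero. \qed

\medskip
\paragraph{{\bf Proof of Lemma \ref{split}}}
The equations are invariant under translations, Galilean transformations, dilations of $(t,y)$, and dilations of $(y,u,\eta)$. These transformations preserve differences of $\cL$. So we may assume that $\cC=(0,1)^2$, $k=0$ and $V=1$. Then
\beq\label{thin}
\bar\rho<(\theta/4)^{1/\theta}.
\eeq
In $\cC$ we have $|D^2\Phi|\le C\rho$. By convexity, after subtracting an affine function from $\Phi$,
\beq\label{lip}
|\nabla\Phi|\le C\bar\rho\qquad\text{in }[\tfrac14,\tfrac34]^2 .
\eeq
Let $\Sigma=[0.45,0.55]^2$ and $N_1=C_3N$, where $C_3$ is a large absolute constant. Put $h_0=\theta^{N_1+2}$.

We say that $P=(T,Y)\in\Sigma$ is \emph{$\ve$-light} if one of the intervals $(Y+\ve,Y+2\ve)$ and $(Y-2\ve,Y-\ve)$ has mass at most $\ve^{N_1}\bar\rho$ at time $T$. If $P$ is not $\ve$-light, then \eqref{coer}, with $Y'=Y\pm\ve$, gives
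\beq\label{conf}
G(X)<\ve^{N_1+1}\bar\rho\quad\Longrightarrow\quad x(T,Y-2\ve)<x(X)<x(T,Y+2\ve).
\eeq

\smallskip
\noindent\emph{Step 1. The case of many light points.}
Suppose that, for $\ve=\theta$ or for $\ve=\theta h_0$, at least one tenth of $\Sigma$ is $\ve$-light. Divide $\cC$ into equal squares with side between $\ve/8$ and $\ve/4$. Since $|u|\le1$, a square containing the midpoint of a light interval has mean density at most $C\ve^{N_1-1}\bar\rho$. Such squares have total area at least $|\Sigma|/20$. The other squares contribute at most $1$ to the mean change of $\log\bar\rho$, because $\log s\le s$. So the mean change of $\cL$ is at most
\[
-\frac{|\Sigma|}{20}(N_1-1)\log\frac1\ve+C+2N\log\frac8\ve .
\]
This is less than $-1$ if $C_3$ is large.

From now on, we assume that for both values of $\ve$, less than one tenth of $\Sigma$ is $\ve$-light.

\smallskip
\noindent\emph{Step 2. Good points.}
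Let $\ve_4=\ve_1/10$ and $h_j=(1-\ve_4)^jh_0$. For $P\in\Sigma$, let $\ell(P)$ be the length, at time $T-h_3$, of the interval
\[
\{x(T,Y-2\theta h_0)<x<x(T,Y+2\theta h_0)\}.
\]
By Fubini's theorem, $\int\ell(T,Y)\,dY\le4\theta h_0$. So at least half of the points of $\Sigma$ are \emph{good}, meaning that they are neither $\theta$-light nor $\theta h_0$-light, and $\ell(P)\le C\theta h_0$.

Fix a good point $P$, and put $\mu_j=\mu(h_j)$. By \eqref{lip}, $\mu_j\le C\bar\rho h_j$. By \eqref{conf} and $|u|\le1$, the set $\{G<\theta^{N_1+1}\bar\rho,\ h\le h_0\}$ lies in $[\frac14,\frac34]^2$. It contains $\{G\le\mu_0,\ h\le h_0\}$. Set
\[
\delta_*=\tfrac1{16}(\theta h_0)^{N_1+1}\bar\rho,\qquad J=\lceil\log^4(1/\theta)\rceil .
\]
Note that $\log(\bar\rho/\delta_*)\le C\log^3(1/\theta)$.

We claim that there are $j<J$ and $\delta$, with $\delta_*/(32J)\le\delta\le C\bar\rho h_j$, such that
\beq\label{gain}
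h\big(|u-\zeta|+\eta\big)\le(1-\ve_1)h_j\quad\text{in }\{G<\mu_{j+1}+\tfrac\delta2,\ h_{j+2}<h<h_{j+1}\}.
\eeq
We will apply Lemma \ref{cool} with $h'=A=h_j$ and $h''=h_{j+3}$. In both cases below, $\Omega\subset\cC$, so $h\eta\le A$ in $\Omega$. The first condition in \eqref{coolhyp} holds for small $\theta$, because \eqref{thin} gives
\[
\eta_*(\delta/h_j^2)\le\theta^{-1}(\theta/4)^{1/\gamma}\exp(C\theta J),
\]
and the right side tends to $\frac14$ as $\theta\to0$.

\emph{Case I: $\mu_0>\delta_*/2$.}
We have $\mu_J\le C\bar\rho h_J<\delta_*/(4J)$. So the largest of all the differences $\mu_j-\mu_{j+1}$ is at least $\delta_*/(4J)$, and it occurs at some $j<J$. Call it $8\delta$. Take $\alpha=0$ and $\Theta_0=G-\mu_j+4\delta$. Then $\Theta_0\ge4\delta$ when $h=h_j$. By maximality, $\Theta_0\ge-20\delta$ when $h\ge h_{j+3}$. Lemma \ref{cool} gives \eqref{gain}.

\emph{Case II: $\mu_0\le\delta_*/2$.}
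Take $j=0$, $\delta=\delta_*$ and
\[
\alpha=\frac{5\delta}{1/h_1-1/h_0}\le C\delta h_0,\qquad\Theta_0=G-\delta+\alpha\Big(\frac1{h_1}-\frac1h\Big).
\]
Then $\Theta_0\ge4\delta$ when $h=h_0$, and $\Theta_0\ge G-12\delta$ when $h\ge h_3$. Thus $\Omega\subset\{G<16\delta\}$. By \eqref{ray}, a ray which meets $\Omega$ still has $G<16\delta$ at time $T-h_3$. So \eqref{conf}, with $\ve=\theta h_0$, gives
\[
\operatorname*{osc}_\Omega\zeta\le\ell(P)/h_3\le C\theta .
\]
Hence \eqref{coolhyp} holds. Since $\mu_1\le\delta/2$, Lemma \ref{cool} again gives \eqref{gain}.

\smallskip
\noindent\emph{Step 3. A disc on which the range of the Riemann invariants is smaller.}
Let $X_0$ minimize $G$ at time $T-h_{j+1}$, and let $k'=\zeta(X_0)$. Every interval has positive mass and $|u|\le1$, so \eqref{dG} gives $|k'|\le1$. Let $X_P$ be the point of the ray through $X_0$ with $h=(1-\ve_4/2)h_{j+1}$.

For $X$ near $X_P$, let $X^-$ be the point at time $T-h_{j+1}$ on the ray through $X$. Put
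\[
\Gamma(X)=\Phi(P)-\Phi(X)+h\,\frac{\Phi(X^-)-\Phi(X)}{h_{j+1}-h}.
\]
Convexity along the ray gives $G(X)\le\Gamma(X)\le G(X^-)$. In particular, $\Gamma(X_P)\le\mu_{j+1}$. By \eqref{lip}, $|\nabla\Gamma|\le C\bar\rho$ within distance $\ve_4h_j/8$ of $X_P$.

Let $r=\exp(-J)$. The ratios $r\bar\rho/\delta$ and $r/h_j$ tend to zero as $\theta\to0$. So the disc of radius $r$ about $X_P$ lies in the set in \eqref{gain}, and $|\zeta-k'|\le\ve_1/4$ on it. Therefore
\beq\label{disc}
|u-k'|+\eta\le V':=1-\ve_1/2\qquad\text{on this disc.}
\eeq

\smallskip
\noindent\emph{Step 4. The partition.}
One index $j<J$ is shared by a set of good points of area at least $|\Sigma|/(2J)$. Fix this $j$, and fix $T$. As a function of $X$, the function $G$ depends on $Y$ only through an additive constant and the term $-Yx$. Since $x$ is strictly increasing in $y$, the position of $X_0$ is nondecreasing in $Y$. So the position of $X_P$ increases by at least $\ve_4/2$ times the increment of $Y$.

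Divide $\cC$ into equal squares with side between $r/4$ and $r/2$. By the last paragraph and Fubini's theorem, the squares containing some $X_P$ have total area at least $1/(CJ)$.

By \eqref{disc}, each such square contains a cell with parameters $k'$ and $V'$, whose height is a quarter of the side. This cell occupies at least $\frac1{32}$ of the square. Fill the rest of the square with maximal dyadic subsquares. Those of generation $i$ occupy a proportion at most $C2^{-i}$. All the squares are cells with $k=0$ and $V=1$.

For this partition, the mean of $\log\bar\rho$ does not increase, by Jensen's inequality. The mean of $\theta^{-1}\log V$ is at most $-1/(C\theta J)$. The mean of $-2N\log(Vd)$ is at most $CNJ$. So the mean change of $\cL$ is at most
\[
-\frac1{C\theta J}+CNJ .
\]
Since $N$ and $J$ are bounded by powers of $\log(1/\theta)$, this is less than $-1$ for small $\theta$. \qed

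\medskip
\paragraph{{\bf Proof of Corollary \ref{cor}}}
In Eulerian coordinates, the data are bounded, Lipschitz and away from vacuum. Take a bounded entropy solution with these data. It satisfies \eqref{H}. By Theorem \ref{thm1}, the map $(t,y)\mapsto(t,x)$ is a homeomorphism. By Theorem \ref{thm2}, it carries $dy\,dt$ to $\tau\,dx\,dt$, with $\tau=1/\rho$. This gives the stated integrability of $\tau$.

For a test function $\varphi(t,x)$,
\[
\iint(\tau\varphi_t-u\varphi_x)\,dx\,dt=\iint\partial_t\big[\varphi(t,x(t,y))\big]\,dy\,dt=-\int\tau_0\,\varphi(0,x)\,dx .
\]
This is the first equation of \eqref{psys}. The second equation and the energy inequality follow by testing \eqref{ent} with $\varphi(t,x(t,y))$, for $\psi(\xi)=\pm\xi$ and $\psi(\xi)=\xi^2/2$. \qed

\end{document}
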